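\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{Theorem}{Theorem}
\renewcommand{\theTheorem}{\Alph{Theorem}}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\e{\varepsilon}
\def\dd{\delta}
\def\la{\lambda}
\def\pa{\partial}
\def\Sg{\Sigma}
\def\yy{\langle y\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sech}{sech}

\begin{document}
\title[The Yamabe equation with a singular set]{Sharp Harnack inequality and asymptotic symmetry for the Yamabe equation with a singular set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study positive solutions of the Yamabe equation, for an arbitrary smooth metric, outside a closed set $\Sg$ of zero capacity. For $n\le29$ we prove a Harnack type inequality which contains the bound $u\le C\dist(x,\Sg)^{-(n-2)/2}$, previously known for flat metrics and for isolated singularities. For regular solutions and $25\le n\le29$ it gives $(\sup u)^\theta\inf u\le C$ with $\theta=\frac{34-n}{n-2}$, and we show that this exponent is optimal. When $\Sg$ is a submanifold, we prove that solutions are asymptotically symmetric about $\Sg$ for $n\le13$, and that this fails in every dimension $n\ge14$.
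\end{abstract}
\maketitle

\section{Introduction}

This paper concerns positive solutions of the Yamabe equation with a singular set:
\begin{equation}\label{eq}
-L_gu=u^p\quad\text{in }B_3\setminus\Sg,\qquad u>0,\quad u\in C^2(B_3\setminus\Sg).
\end{equation}
Here $g$ is a smooth metric on the closed ball $\overline{B_3}\subset\R^n$, $n\ge3$, and
\[
L_g=\Delta_g-c_nR_g,\qquad c_n=\frac{n-2}{4(n-1)},\qquad p=\frac{n+2}{n-2},\qquad \dd=\frac{n-2}2 .
\]
The set $\Sg$ is relatively closed, has zero Newtonian capacity, and may be empty. Every solution extends across $\Sg$ as a positive supersolution, so $\inf_{B_2}u>0$. We put $d(x)=\min\{1,\dist(x,\Sg)\}$.

If $\Sg$ is a smooth submanifold of dimension at most $n-2$, let $S_r(z)$ be the image under $\exp_z$ of the sphere of radius $r$ in the normal space at $z\in\Sg$. We call $u$ \emph{asymptotically symmetric} if
\[
\lim_{r\to0}\ \sup_{z\in\Sg\cap B_{1/2}}\frac{\max_{S_r(z)}u}{\min_{S_r(z)}u}=1 .
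\]

For the flat metric, the theorem of Caffarelli, Gidas and Spruck \cite{CGS} on isolated singularities has the following companions, due to Schoen and to Chen and Lin (see also \cite{JQSX}).

\begin{Theorem}\cite{S,CL}\label{A}
Let $g$ be Euclidean and let $u$ solve \eqref{eq}.
\begin{itemize}
\item[(1)] If $\Sg=\emptyset$, then $\sup_{B_1}u\cdot\inf_{B_2}u\le C(n)$.
\item[(2)] In general $u\le Cd^{-\dd}$ in $B_1\setminus\Sg$, for some $C$ depending on $u$.
\item[(3)] If $\Sg$ is a smooth submanifold of dimension at most $n-2$, then $u$ is asymptotically symmetric.
\end{itemize}
\end{Theorem}

The proofs use reflections, which a general metric does not admit. Li and Zhang \cite{LZ} extended (1) to all metrics for $n=3,4$. Regular solutions are controlled up to $n=24$ by the blow-up analysis of Khuri, Marques and Schoen \cite{KMS}, and compactness fails for $n\ge25$ by Brendle \cite{B} and Brendle and Marques \cite{BM}. Isolated singularities on curved backgrounds were treated by Marques \cite{M} for $n\le5$, by Xiong and Zhang \cite{XZ} for $n=6$, and by Han, Xiong and Zhang \cite{HXZ} under a flatness condition. That case was recently settled by Han, Jiang, Wang, Xiong and Zhang.

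\begin{Theorem}\cite{H1,H2}\label{B}
Let $\Sg=\{0\}$. If $3\le n\le29$, then the singularity is removable or $u$ is asymptotic to a radial Fowler solution. For every $n\ge30$ there are a smooth metric and a solution for which $|x|^\dd u$ is unbounded near $0$.
\end{Theorem}

To our knowledge it has remained open whether (2) and (3) hold on curved backgrounds when the singularities are not isolated, and what replaces (1) beyond dimension $24$. Our first result treats (1) and (2) together.

\begin{theorem}[Harnack inequality]\label{T1}
Let $3\le n\le29$, $0<\theta<1$ and $\theta\le\frac{34-n}{n-2}$. There is $C=C(n,\theta,g)$, independent of $\Sg$, such that every solution of \eqref{eq} satisfies
\begin{equation}\label{har}
u(x)\le Cd(x)^{-\dd}+C\Big(\inf_{B_2}u\Big)^{-1/\theta},\qquad x\in B_1\setminus\Sg .
\end{equation}
In particular, Theorem \ref{A}(2) holds for every smooth metric when $n\le29$.
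\end{theorem}

By Theorem \ref{B}, inequality \eqref{har} is false for every $\theta>0$ when $n\ge30$. For $\Sg=\emptyset$ it says that $(\sup_{B_1}u)^\theta\inf_{B_2}u\le C$ whenever $\sup_{B_1}u$ is large. Thus for $25\le n\le29$ a sequence of regular solutions can blow up only if its infimum tends to zero at a definite rate. This rate is the right one.

\begin{theorem}[Optimality of the exponent]\label{T2}
Let $25\le n\le29$. There are a smooth metric $g$ and solutions $u_j$ of \eqref{eq} with $\Sg=\emptyset$ such that $\sup_{B_1}u_j\to\infty$ and
\[
\Big(\sup_{B_1}u_j\Big)^\theta\inf_{B_2}u_j\to\infty\qquad\text{for every }\theta>\frac{34-n}{n-2}.
\]
\end{theorem}

For $n\le24$ the exponent in Theorem \ref{T1} is not claimed to be optimal, and the new content is the presence of $\Sg$.

Theorem \ref{B} suggests that Theorem \ref{A}(3) should also persist up to dimension $29$. It does not.

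\begin{theorem}[Asymptotic symmetry for $n\le13$]\label{T3}
Let $3\le n\le13$ and let $\Sg$ be a smooth submanifold of dimension at most $n-2$. Then every solution of \eqref{eq} is asymptotically symmetric.
\end{theorem}

\begin{theorem}[Loss of symmetry for $n\ge14$]\label{T4}
For every $n\ge14$ there are a real analytic metric $g$, a smooth submanifold $\Sg$ of dimension $n-2$, and a solution of \eqref{eq} which is not asymptotically symmetric.
\end{theorem}

We do not determine the threshold for submanifolds of each fixed smaller dimension.

Our method is related to an idea of Chen, Yang and Yu \cite[Lemmas 5.2 and 5.3]{CYY}, who studied a weakly coupled critical system in a punctured ball. They normalize a solution by the depth of a deep valley, and the Pohozaev identity forces one coefficient of the linear limit to vanish. They then bound the same coefficient from below by an integral of the positive source term against a positive weight. A part of this flux integral, far from the valley, is already too large.

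We also use a positive flux integral, near a bubble $U$ of scale $\mu$. The positive source is now the Taylor remainder
\[
N=u^p-U^p-pU^{p-1}(u-U)\ge0,
\]
and the weight is a Jacobi field of $U$ which is positive outside a ball. The singular set and all other bubbles enter only through $N$, with a favorable sign, so nothing needs to be known about them. In particular we use no theory of isolated simple blow-up points. The flux is at least $c\mu^\dd\inf u$, and it has to be balanced by a quadratic form in the Taylor coefficients of the metric. This form and its splitting into blocks come from \cite{B,KMS}, and the dimension $29$ was discovered in \cite{H1,H2}. We need the positivity of the form up to degree seven, and we give a complete proof of it.

Section 2 treats the quadratic form, and Section 3 the flux inequality. Theorems \ref{T1} and \ref{T3} are proved in Section 4. The examples are built in Section 5, from metric perturbations of the kind introduced in \cite{B,BM}. The letters $C,c$ stand for positive constants whose values may change.

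\section{Positivity of the quadratic form}

Let $\yy=(1+|y|^2)^{1/2}$ and
\[
U(y)=(n(n-2))^{\dd/2}\yy^{-2\dd},\qquad U_{\xi,\la}(y)=\la^{-\dd}U\Big(\frac{y-\xi}\la\Big).
\]
By \cite{CGS}, the bubbles $U_{\xi,\la}$ are all the positive solutions of $-\Delta u=u^p$ in $\R^n$. The decaying solutions of $\Delta Z+pU^{p-1}Z=0$ are spanned by
\[
Z_0=\frac{|y|^2-1}{|y|^2+1}\,U,\qquad Z_a=\frac{2y_a}{|y|^2+1}\,U\quad(1\le a\le n).
\]
These are $\dd^{-1}\pa_\la U_{\xi,\la}$ and $\dd^{-1}\pa_{\xi_a}U_{\xi,\la}$ at $(\xi,\la)=(0,1)$.

Fix $\gamma\in(\dd/2,\dd)$. Let $\mathcal X$ be the space of trace free symmetric matrix fields on $\R^n$ with
\[
\|h\|=\sum_{k\le3}\sup\yy^{k-\gamma}|\pa^kh|<\infty .
\]
Let $\mathcal P\subset\mathcal X$ consist of the polynomials $H$ with $H(y)y=0$ whose homogeneous parts have degrees $2\le k<\gamma$.

The metric $e^h$ has determinant one. Its conformal Laplacian is $\Delta+L_1+L_2$ up to terms cubic in $h$, where $L_1,L_2$ are the symmetric operators
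\begin{align*}
L_1f&=-\pa_i(h_{ij}\pa_jf)-c_n(\pa_i\pa_jh_{ij})f,\\
L_2f&=\tfrac12\pa_i((h^2)_{ij}\pa_jf)+c_n\big(\pa_i(h_{ij}\pa_kh_{jk})-\tfrac12|\dv h|^2+\tfrac14|\pa h|^2\big)f ;
\end{align*}
see \cite{B,KMS}. Fix a cutoff $\chi\in C_c^\infty(\R^n)$ with $\chi\ge0$ and $\chi\not\equiv0$.

\begin{lemma}\label{Lz}
For $h\in\mathcal X$ there is a unique $z=z(h)$ such that
\[
-\Delta z-pU^{p-1}z=L_1U,\qquad\int\chi zZ_a=0\quad(0\le a\le n),
\]
and $|\pa^kz|\le C\|h\|\yy^{\gamma+2-n-k}$ for $k\le2$.
\end{lemma}

\begin{proof}
For every bubble $V$ the tensor $\pa_iV\pa_jV-c_n\pa_i\pa_j(V^2)$ is a multiple of the identity. Hence $\int VL_1V=0$, and differentiating in the parameters gives $\int Z_aL_1U=0$. Moreover $|L_1U|\le C\|h\|\yy^{\gamma-n}$ with $0<\gamma<n-2$. The claim follows from the Fredholm alternative in the space with weight $\yy^{\gamma+2-n}$ and from Schauder estimates.
\end{proof}

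For a linear combination $Z$ of the $Z_a$ define
\[
Q_Z(h)=\int Z\Big(L_2U+L_1z+\frac{p(p-1)}2U^{p-2}z^2\Big),\qquad
B(h)=\frac12\int(UL_2U+zL_1U).
\]
Both are continuous quadratic forms on $\mathcal X$, because $\gamma<\dd$.

\begin{lemma}\label{Lder}
For $H\in\mathcal P$ we have $\dd\,Q_{Z_0}(H)=\frac d{d\la}\big|_{\la=1}B(H(\la\,\cdot))$. If $H$ is homogeneous of degree two, then $Q_{Z_a}(H)=0$ for $a\ge1$.
\end{lemma}

\begin{proof}
Put $U_\la=U_{0,\la}$ and $z_\la(y)=\la^{-\dd}z(H(\la\,\cdot))(y/\la)$. By scaling,
\[
B(H(\la\,\cdot))=\int\Big(\tfrac12U_\la L_2U_\la+z_\la L_1U_\la+\tfrac12z_\la(\Delta+pU_\la^{p-1})z_\la\Big),
\]
with $L_1,L_2$ formed from $H$. When we differentiate, the terms with $\pa_\la z_\la$ cancel by the equation of $z_\la$, and the first claim follows.

If $H$ has degree two, then $\pa_i\pa_jH_{ij}$ is a constant. It is zero because $y\cdot\dv H=-\tr H=0$. So $z=0$, and $L_2U$ is even while $Z_a$ is odd.
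\end{proof}

\begin{proposition}\label{Ppos}
If $n\le29$ and $\gamma\le8$, then $Q_{Z_0}(H)>0$ for all $H\in\mathcal P\setminus\{0\}$.
\end{proposition}

\begin{proof}
{\bf Step 1. Splitting into blocks.} Since $Hy=0$ and $U$ is radial, $L_1U=-c_n(\pa_i\pa_jH_{ij})U$ and
\[
B(H)=\frac{c_n}8\int U^2\big(|\pa H|^2-2|\dv H|^2\big)+\frac12\int zL_1U .
\]
Put $m=n-1$, $r=|y|=e^t$ and $w=r^\dd U$, a constant multiple of $(\cosh t)^{-\dd}$. Write $H=\sum_Y\phi_Y(t)Y$, where $Y$ runs over the standard orthonormal basis of trace free symmetric tensor harmonics on $\mathbb S^m$ \cite{RO}. They are of three types, indexed by $l\ge2$, with $\kappa=l(l+m-1)$:
\begin{itemize}
\item[(I)] $Y$ is divergence free;
\item[(II)] $Y$ is the symmetrized derivative of a divergence free vector harmonic;
\item[(III)] $Y$ is the trace free Hessian of a scalar harmonic.
\end{itemize}
Their data are as follows.
\[
\begin{array}{c|c|c|c|c}
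\text{type}&\text{eigenvalue of }\nabla^*\nabla&\|\dv Y\|^2&\Lambda&k_0\\ \hline
\text{I}&\kappa-2&0&\kappa&l\\
\text{II}&\kappa-m-2&\frac12(\kappa-m)&0&l+1\\
\text{III}&\kappa-2m&\frac{m-1}m(\kappa-m)&-\frac{m-2}m\kappa&l+2
\end{array}
\]
Here $\Lambda=\|\nabla Y\|^2+2-2\|\dv Y\|^2$.

The function $\phi_Y$ is a combination of the $e^{kt}$ with $k\in\{k_0,k_0+2,\dots\}$ and $k<\gamma$. Indeed, let $H^{(k)}$ be the part of $H$ of degree $k$. According to the type, $\int_{\mathbb S^m}H^{(k)}\cdot Y$ is the pairing of the polynomial $H^{(k)}$, $\dv H^{(k)}$ or $\dv\dv H^{(k)}$ with spherical harmonics of degree $l$.

The divergences of different $Y$ are orthogonal. Also $\dv\dv Y$ vanishes for types I and II, and has squared norm $\kappa\|\dv Y\|^2$ for type III. Separating variables in the equation of $z$, we get $B(H)=\frac{c_n}8\sum_Yq_Y(\phi_Y)$ with
\begin{equation}\label{qY}
q_Y(\phi)=\int_\R w^2(\phi'^2+\Lambda\phi^2)\,dt+C_Y\langle w\phi,A^{-1}(w\phi)\rangle_{L^2(\R)} .
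\end{equation}
Here $C_Y=0$ for types I and II, $C_Y=(\frac{m-1}m)^2\kappa(\kappa-m)$ for type III, and
\[
A=-\pa_t^2+\kappa+\dd^2-(\dd+1)(\dd+2)\sech^2t .
\]
By Lemma \ref{Lder} we must show, for each $Y$, that the matrix with entries $(k+k')\,q_Y(e^{kt},e^{k't})$ is positive definite. Its indices satisfy $k\le7$ and $k<\dd$. We use the beta integrals
\[
b_k=\int_\R e^{kt}w^2\,dt,\qquad\frac{b_{k+2}}{b_k}=\frac{n-2+k}{n-4-k}.
\]

{\bf Step 2. Types I and II.} The entries are $(k+k')(kk'+\Lambda)b_{k+k'}$ with $\Lambda\ge0$. So it is enough that the matrix $\mathcal H=(\frac12(k+k')b_{k+k'})$ be positive definite. This is clear for one index. For two indices $k,k+2$ it is equivalent to
\[
k(k+2)\big((n-2)^2-4(k+1)^2\big)>(k+1)^2\big((n-4)^2-4(k+1)^2\big),
\]
that is, to $n-2<4(k+1)^2$. This holds since $k\ge2$. For the indices $3,5,7$ we have $n\ge17$ and
\[
\det\mathcal H=\frac{480\,b_6^3\,(n-2)^2(n-3)(n+4)^2(n+6)(36-n)}{(n-10)^3(n-12)^3(n-14)^2(n-16)}>0 .
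\]
The only other block has indices $2,4,6$. It is of type I with $l=2$, so $\Lambda=2n$, and $n\ge15$. Its leading minors of orders one and two are positive by the above, and
\begin{multline*}
\det\Big(\tfrac14(k+k')(kk'+2n)b_{k+k'}\Big)\\
=-\frac{768\,b_4^3\,(n-2)(n+2)^3(n+4)^2(n+6)}{(n-8)^3(n-10)^3(n-12)^2(n-14)}\,P(n),
\end{multline*}
where $P(n)=n^3-37n^2+246n-432$. Now $P$ is convex on $[15,29]$, $P(15)=-1692$ and $P(29)=-26$. So this block is positive definite.

{\bf Step 3. Type III.} Let $M=-\pa_t^2+\kappa+\dd^2-\dd(\dd-1)\sech^2t$. We claim that
\begin{equation}\label{darb}
q_Y(\phi)=\langle F,M^{-1}F\rangle,\qquad F=w\Big(\phi''-\frac\kappa m\phi\Big).
\end{equation}
We use the classical Darboux factorization. Put $a_\nu=\pa_t+\nu\tanh t$ and $S=a_\dd a_{\dd+1}$. Since $m=2\dd+1$,
\[
A=a_{\dd+1}^*a_{\dd+1}+\kappa-m,\qquad a_{\dd+1}a_{\dd+1}^*=a_\dd^*a_\dd+m,\qquad M=a_\dd a_\dd^*+\kappa .
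\]
Hence $A$ and $M$ are positive, $SA=MS$, and $S^*S=(A-\kappa)(A-\kappa+m)$. For $v=w\phi$ we have $a_\dd v=w\phi'$ and $mF=2\dd Sv-Mv$. Therefore
\begin{multline*}
m^2\langle F,M^{-1}F\rangle=4\dd^2\kappa(\kappa-m)\langle v,A^{-1}v\rangle\\
+4\dd^2\langle(A-2\kappa+m)v,v\rangle-4\dd\langle Sv,v\rangle+\langle Mv,v\rangle .
\end{multline*}
With $I=\|a_\dd v\|^2$ and $J=\int v^2\sech^2t$, integration by parts gives
\begin{gather*}
\langle Av,v\rangle=I+\kappa\|v\|^2-2(\dd+1)J,\qquad\langle Mv,v\rangle=I+\kappa\|v\|^2+2\dd J,\\
\langle Sv,v\rangle=-I+\dd m\|v\|^2+\big(\tfrac12-2\dd(\dd+1)\big)J .
\end{gather*}
The terms with $J$ cancel, and we obtain \eqref{darb}.

Since $k^2>\kappa/m$, it remains to study the matrix $((k+k')\beta_{kk'})$, where $\beta_{kk'}=\langle wr^k,M^{-1}(wr^{k'})\rangle$. Its diagonal is positive. As $k_0\ge4$, the only larger blocks have two indices $k=l+2$ and $k+2$. Direct differentiation gives
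\begin{align*}
M\big(wr^{k-2}(1+r^2)\big)&=2(n-4)(k-1)\,wr^k,\\
M\big(wr^{k-2}(1+r^2)^2\big)&=\big(2k(n-6)(1+r^2)-4(n-4)\big)wr^k .
\end{align*}
From these identities and the recursion for $b_k$,
\[
\frac{\beta_{k,k+2}}{\beta_{kk}}=\frac{n-4+2k}{n-4-2k},\qquad
\frac{\beta_{k+2,k+2}}{\beta_{k,k+2}}=\frac{n-2+2k-\frac{4(n-4)}{k(n-6)}}{n-6-2k}\ge\frac{n-4+2k}{n-6-2k}.
\]
For $k\ge4$ and $n\le29$ it follows that
\[
\frac{\beta_{kk}\beta_{k+2,k+2}}{\beta_{k,k+2}^2}\ge1+\frac2{n-6-2k}>\frac{(k+1)^2}{k(k+2)} .
\]
This is the required positivity.
\end{proof}

\section{A flux inequality for bubbles}

Let $Z=Z_0+\sum_{a\ge1}\beta_aZ_a$ with $\beta\in\R^n$. Then
\begin{equation}\label{Zb}
Z=\frac{|y+\beta|^2-1-|\beta|^2}{1+|y|^2}\,U,
\end{equation}
so $\{Z\le0\}$ is a closed ball. We take the cutoff $\chi$ of Section 2 with support in this ball.

\begin{proposition}\label{Pflux}
Assume that $Q_Z>0$ on $\mathcal P\setminus\{0\}$. Let $u_j$ solve \eqref{eq} with singular sets $\Sg_j$, and let $x_j\in B_{3/2}$ and $\mu_j\to0$. Identify the tangent space at $x_j$ with $\R^n$ by an orthonormal frame. Suppose that, on a fixed neighborhood of $\{Z\le0\}$, the functions $\mu_j^\dd u_j(\exp_{x_j}(\mu_jy))$ have no singular points and converge to $U$ in $C^2$. Then
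\[
\limsup_{j\to\infty}\ \mu_j^{\dd-2\gamma}\inf_{B_2}u_j<\infty .
\]
\end{proposition}

\begin{proof}
Write $\mu=\mu_j$ and $\iota=\inf_{B_2}u_j$. Suppose that $\mu^{\dd-2\gamma}\iota\to\infty$ along a subsequence. Fix an open ball $D\supset\{Z\le0\}$ whose closure lies in the interior of the given neighborhood. Then $Z\ge cU$ outside $D$.

{\bf Step 1. Coordinates.} Take conformal normal coordinates of high order at $x_j$ \cite[Theorem 5.1]{LP}. Then make the determinant exactly one by a further conformal factor, which equals one to the same order. On a small fixed ball $|x|<3r_0$ the metric becomes $e^{\tilde h}$, where $\tr\tilde h=0$ and the Taylor polynomial of $\tilde h$ of degree less than $\gamma$ belongs to $\mathcal P$. All bounds are uniform in $j$. We transform $u_j$ accordingly, and cut off $\tilde h$ between $|x|=2r_0$ and $|x|=3r_0$.

By the implicit function theorem there are $\la_j\to1$ and $\xi_j\to0$ such that, in the variable $y$ given by $x=\mu(\la_jy+\xi_j)$, the function $u=(\la_j\mu)^\dd u_j$ satisfies
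\begin{equation}\label{orth}
\int\chi(u-U)Z_a=0\qquad(0\le a\le n).
\end{equation}
Let $h(y)=\tilde h(x)$, let $L$ be the conformal Laplacian of $e^h$, and put $\e=\|h\|$ and $z=z(h)$. Taylor's formula gives $H_j\in\mathcal P$ with $\|H_j\|\le C\mu^2$ and
\begin{equation}\label{hH}
\|h-H_j\|\le o(1)\|H_j\|+C\mu^\gamma .
\end{equation}
In particular $\e\to0$. Also $|\pa^kh|\le C\yy^{-k}$ for $k\le2$.

Let $\Omega$ and $\Omega'$ be the balls in $y$ corresponding to $|x|<r_0$ and $|x|<2r_0$. Let $G$ be the Dirichlet Green function of $-L$ in $\Omega'$. For small $r_0$ the following facts are standard. The function $G$ is symmetric, $0\le G\le C|y-y'|^{2-n}$, and $G\ge c|y-y'|^{2-n}$ on $\overline\Omega\times\overline\Omega$. Off the diagonal, $G$ converges locally uniformly to the Newtonian kernel $\Gamma$.

{\bf Step 2. The flux is large.} The function $u$ is a positive supersolution in $\Omega'$. Its reduced function on $\overline\Omega$ is a Green potential. So $u=G\nu$ in $\Omega$, where $\nu$ is a finite positive measure on $\overline\Omega$ with $\nu\ge u^p\,dy$ in $\Omega$. In $D$ we have $\nu=u^p\,dy$. By convexity,
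\[
N:=\nu-1_\Omega\big(U^p+pU^{p-1}(u-U)\big)\,dy
\]
is a nonnegative measure. We normalize by
\[
\tau=\int U\,dN+\e^2 .
\]
We have $u\ge c\mu^\dd\iota$ in $\Omega$ and $\int_\Omega G(y,y')\,dy\le C\mu^{-2}$. Integrating $u=G\nu$ over $\Omega$ gives $\nu(\overline\Omega)\ge c\mu^{-\dd}\iota\to\infty$. Young's inequality gives $N\ge\frac12\nu-CU^p\,dy$. Since $U\ge c\mu^{2\dd}$ on $\overline\Omega$, we conclude that
\begin{equation}\label{flux}
\tau\ge\int U\,dN\ge c\mu^\dd\iota,\qquad\text{and so}\quad\mu^{2\gamma}=o(\tau).
\end{equation}

{\bf Step 3. The flux controls the error.} Put $\psi=u-U-z$. We have
\[
-L(U+z)=U^p+pU^{p-1}z-E,\qquad E=(L-\Delta-L_1)U+(L-\Delta)z,
\]
and $|E|\le C\e^2\yy^{2\gamma-n}$. We represent $U+z$ in $\Omega'$ by Green's formula. The boundary values and the sources in $\Omega'\setminus\Omega$ contribute at most
\[
C\big(\mu^{2\dd}+\e\mu^{2\dd-\gamma}+\e^2\mu^{2\dd-2\gamma}\big)\le C\mu^{2\dd-2\gamma}(\mu^{2\gamma}+\e^2)=o(\tau).
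\]
Therefore, uniformly in $\Omega$,
\begin{equation}\label{rep}
\psi=G\big(1_\Omega(pU^{p-1}\psi+E)+N\big)+o(\tau).
\end{equation}

Let $d\sigma=U^{p+1}dy$, which is a multiple of the round measure of $\mathbb S^n$ under stereographic projection. Define
\[
f=\frac{1_\Omega\psi}U,\qquad K=\frac{\Gamma(y-y')}{U(y)U(y')},\qquad K_j=\frac{1_\Omega(y)1_\Omega(y')G(y,y')}{U(y)U(y')} .
\]
The kernel $K$ is a multiple of the chordal distance to the power $2-n$. Moreover $0\le K_j\le CK$ and $K_j\to K$ almost everywhere.

Fix $q\in(1,\frac n{n-2})$; the norms in this step are taken with respect to $\sigma$. The functions $K(\cdot,y')$ and $1/U$ are uniformly bounded in $L^q$, and $\int U|E|\,dy\le C\e^2$. So \eqref{rep} gives
\[
\|f-pK_jf\|_q\le C\tau,\qquad\|f\|_q\le C(\|f\|_1+\tau).
\]
The functions $\int|K_j-K|(y,\cdot)\,d\sigma(y)$ are bounded and tend to zero almost everywhere. Hence $\|(K_j-K)f\|_1=o(1)\|f\|_q$.

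The operator $K$ is compact on $L^1$, and the kernel of $I-pK$ is spanned by the $Z_a/U$. By \eqref{orth} and Lemma \ref{Lz} we have $\int\chi\psi Z_a=0$ for all $a$. Thus $\|f\|_1\le C\|f-pKf\|_1\le C\tau+o(1)\|f\|_q$, and
\begin{equation}\label{fq}
\|f\|_q\le C\tau .
\end{equation}
Since $\psi\to0$ uniformly in $D$, it follows that
\begin{equation}\label{psi2}
\int_D\psi^2=o(\tau).
\end{equation}

{\bf Step 4. The balancing identity.} Put $\tilde Z=G(1_\Omega pU^{p-1}Z)$ and $\tilde U=G(1_\Omega U^p)$. Both are bounded by $CU$, and they converge locally uniformly to $Z$ and $U$.

For small $c'>0$, the function $\tilde Z-c'\tilde U$ is a supersolution in $\Omega'\setminus D$. It is positive on $\pa D$ and zero on $\pa\Omega'$. Also $\tilde U\ge cU$ on $\overline\Omega$. The maximum principle gives
\begin{equation}\label{Zpos}
\tilde Z\ge cU\qquad\text{on }\overline\Omega\setminus D .
\end{equation}
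Multiply \eqref{rep} by $pU^{p-1}Z$ and integrate over $\Omega$. By the symmetry of $G$,
\begin{equation}\label{bal}
\int\tilde Z\,dN+\int_\Omega\tilde ZE=p\int_\Omega f\,\frac{Z-\tilde Z}U\,d\sigma+o(\tau)=o(\tau).
\end{equation}
The last equality follows from \eqref{fq}, H\"older's inequality and bounded convergence. After passing to a subsequence, one of two cases occurs.

{\it Case 1: $\e^2=o(\tau)$.} In $D$ we have $N\le C(z^2+\psi^2)$, so $N(D)=o(\tau)$ by \eqref{psi2}. Hence $\int_{\overline\Omega\setminus D}U\,dN=(1+o(1))\tau$. By \eqref{Zpos}, the left side of \eqref{bal} is at least $(c+o(1))\tau$. This is a contradiction.

{\it Case 2: $\e^2\ge c\tau$.} By \eqref{flux} we have $\mu^\gamma=o(\e)$. By \eqref{hH}, along a subsequence $h/\e\to H$ in $\mathcal X$ for some $H\in\mathcal P\setminus\{0\}$. Let $\hat z=z(H)$. Dominated convergence gives
\[
\e^{-2}\int_\Omega\tilde ZE\to\int Z(L_2U+L_1\hat z),
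\]
with $L_1,L_2$ formed from $H$. By \eqref{fq} and \eqref{psi2}, along a further subsequence $(u-U)/\e\to\hat z$ almost everywhere and in $L^2(D)$. We use this convergence in $D$, and Fatou's lemma with \eqref{Zpos} outside $D$, to obtain
\[
\liminf\ \e^{-2}\int\tilde Z\,dN\ge\frac{p(p-1)}2\int ZU^{p-2}\hat z^2 .
\]
Now \eqref{bal} yields $Q_Z(H)\le0$, contrary to the assumption.
\end{proof}

\section{Upper bound and asymptotic symmetry}

\begin{proof}[Proof of Theorem \ref{T1}]
Put $\gamma=\dd(1+\theta)/2$. Then $\dd/2<\gamma<\dd$, and the condition $\theta\le\frac{34-n}{n-2}$ means $\gamma\le8$. If \eqref{har} fails, there are $u_j$, $\Sg_j$ and $\bar x_j\in B_1$ with
\[
u_j(\bar x_j)\ge j\,d_j(\bar x_j)^{-\dd}+j\Big(\inf_{B_2}u_j\Big)^{-1/\theta}.
\]
Let $r_j=d_j(\bar x_j)/2$, and let $x_j$ maximize $(r_j-|x-\bar x_j|)^\dd u_j(x)$ over $B_{r_j}(\bar x_j)$. Put $\mu_j=u_j(x_j)^{-1/\dd}$ and $\rho_j=(r_j-|x_j-\bar x_j|)/2$. Then
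\[
u_j(x_j)\ge u_j(\bar x_j),\qquad\rho_j/\mu_j\to\infty,\qquad u_j\le2^\dd u_j(x_j)\ \text{ in }B_{\rho_j}(x_j).
\]
Along a subsequence the rescaled solutions converge in $C^2_{loc}(\R^n)$ to a bubble. After moving $x_j$ by $O(\mu_j)$ and multiplying $\mu_j$ by a constant, the limit is $U$. We have
\[
\mu_j^{\dd-2\gamma}\inf_{B_2}u_j=\mu_j^{-\dd\theta}\inf_{B_2}u_j\ge c\,j^\theta .
\]
This contradicts Propositions \ref{Ppos} and \ref{Pflux} with $Z=Z_0$.
\end{proof}

For Theorem \ref{T3} we need a known fact about the flat equation (cf.\ \cite{CGS,CL}). Call a function \emph{symmetric about} a linear subspace $P$ if it is invariant under all orthogonal maps that fix $P$ pointwise.

\begin{lemma}\label{Lms}
Let $\dim P\le n-2$, and let $v>0$ solve $-\Delta v=v^p$ in $\R^n\setminus P$. Then $v$ is a bubble or is symmetric about $P$.
\end{lemma}

\begin{proof}
If $v$ is locally bounded near $P$, it extends to an entire solution and is a bubble. Assume that it is not. We recall the moving spheres argument \cite{LiZhu}, which applies because the maximum principle holds across $P$.

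For $x\notin P$, the Kelvin transform $v_{x,\la}$ in the sphere $\pa B_\la(x)$ satisfies $v_{x,\la}\le v$ outside $B_\la(x)$ when $\la$ is small. The radius can be increased as long as $\la<\dist(x,P)$, unless $v_{x,\la}\equiv v$. That identity would make $v$ locally bounded near $P$. So the inequality holds for all $\la<\dist(x,P)$.

Take $x=te$ with a unit vector $e\perp P$, and let $t\to\infty$. Doing this for $e$ and $-e$ shows that $v$ is even with respect to $e^\perp$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $z_j\in\Sg\cap B_{1/2}$ and $r_j\to0$, and put $v_j(y)=r_j^\dd u(\exp_{z_j}(r_jy))$. We choose the frames so that the rescaled submanifolds converge to a fixed linear subspace $P$, which corresponds to $T_{z_j}\Sg$. It suffices to show that a subsequence of $v_j$, suitably normalized, converges in $C^2_{loc}(\R^n\setminus P)$ to a positive function symmetric about $P$.

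By Theorem \ref{T1}, the $v_j$ are locally bounded in the connected set $\R^n\setminus P$. So they satisfy the classical Harnack inequality there, and a subsequence converges to zero or to a positive solution $v$.

If the limit is zero, fix $y_0\notin P$. Then a subsequence of $v_j/v_j(y_0)$ converges to a positive harmonic function on $\R^n\setminus P$. This function extends to a superharmonic function on $\R^n$. It is therefore a constant plus the Newtonian potential of a measure on $P$, and is symmetric about $P$.

If the limit is $v>0$, then by Lemma \ref{Lms} we only have to exclude $v=U_{\xi,\la}$ with $\xi\notin P$. In that case put $x_j=\exp_{z_j}(r_j\xi)$ and $\mu_j=\la r_j$. The solutions rescaled at $(x_j,\mu_j)$ converge to $U$ away from an affine subspace $P'$. It lies in a hyperplane $\{y\cdot e=s\}$ with $|e|=1$ and $s>0$. Take $\beta=e/s$ in \eqref{Zb}. On $P'$,
\[
|y+\beta|^2-1-|\beta|^2=|y|^2+1>0,
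\]
so the ball $\{Z\le0\}$ does not meet $P'$.

Since $n\le13$, we can choose $\gamma\in(\dd/2,\dd)$ with $\gamma\le3$. Every element of $\mathcal P$ is then homogeneous of degree two. By Lemma \ref{Lder} and Proposition \ref{Ppos}, $Q_Z=Q_{Z_0}>0$ on $\mathcal P\setminus\{0\}$. Proposition \ref{Pflux} gives $\inf_{B_2}u\le C\mu_j^{2\gamma-\dd}\to0$, which is impossible.
\end{proof}

\section{Proof of Theorems \ref{T2} and \ref{T4}}

In this section $n\ge14$, so $p<2$. Let $\Pi$ be a coordinate subspace of dimension one or two, and write $x=x^\Pi+x^\perp$. Fix a nonzero algebraic Weyl tensor $W$ on $\Pi^\perp$, and put $Y_{ij}(x)=W_{ikjl}x_k^\perp x_l^\perp$. The entries of $Y$ are harmonic, and $\tr Y=0$, $\dv Y=0$, $Yx=0$.

We use metrics $g=e^h$ with $h=\phi Y$, where $\phi$ is a smooth function of $x^\Pi$ and $|x^\perp|^2$. Then $\dv h=0$, and $\Delta_g$ agrees with $\Delta$ on functions of $x^\Pi$ and $|x^\perp|$. Moreover
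\[
R_g=-\tfrac14|\pa h|^2+O\big(|h|^2|\pa^2h|+|h||\pa h|^2\big).
\]
We take $h$ so small in $C^2(B_4)$ that $-L_g$ is coercive on $H_0^1(B_4)$. All functions and measures below are invariant under $x^\perp\mapsto-x^\perp$. Let $\mathcal I$ consist of $0$ and the indices of the coordinates of $\Pi$.

Let $B=B_r$ with $3<r\le4$. Consider sequences $\mu\to0$, $\xi\in\Pi\cap B_1$ and $\e\le\mu$ with $\mu^{2\dd}=o(\e)$, and put $y=(x-\xi)/\mu$. We assume the following.
\begin{itemize}
\item[(a)] For some $\gamma<\dd$ we have $|\pa^kh|\le C\sqrt\e\,\mu^{-k}\yy^{\gamma-k}$ in $B$ for $k\le2$.
\item[(b)] The function $u_0>0$ is smooth near $\pa B$ and solves $-L_gu_0=u_0^p+\nu_0$ in $B$, where $\nu_0\ge0$ is a measure. It is bounded by $C\e\mu^{-\dd}$ in each $L^q(B)$, $q<\infty$, and in $C^1$ on a fixed neighborhood of $\lim\xi$. It converges in $L^{p+1}(B)$ to a function $u_*$ for which $-L_g-pu_*^{p-1}$ is invertible on $H_0^1(B)$.
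\item[(c)] The measure $\hat\nu\ge0$ has a smooth density on a fixed affine subspace of codimension two. The densities are uniformly bounded and supported in a fixed compact set; $\hat\nu=0$ is allowed.
\end{itemize}
Let $\nu$ be $\e\mu^\dd$ times the image of $\hat\nu$ under $y\mapsto x$, and put $c_0=\int U^p$.

\begin{lemma}\label{Lred}
For small $\mu$ there are numbers $\Phi_a$, $a\in\mathcal I$, depending continuously on the data, with
\[
\Phi_a=\frac{c_n\mu^2}{4\e}\int|\pa_xh|^2UZ_a\,dy+1_{\{a=0\}}\frac{c_0\mu^\dd u_0(\xi)}\e+\int Z_a\,d\hat\nu+o(1)
\]
and with the following property. If all $\Phi_a$ vanish, there is a positive solution of
\[
-L_gu=u^p+\nu_0+\nu\ \text{ in }B,\qquad u=u_0\ \text{ on }\pa B,
\]
such that $u-u_0-U_{\xi,\mu}\to0$ in $L^{p+1}(B)$.
\end{lemma}

\begin{proof}
This is a Lyapunov--Schmidt reduction. In this proof we write $U$ for $U_{\xi,\mu}$ and $Z_a$ for $\mu^{-\dd}Z_a(y)$, and $\|\cdot\|_*$ is the norm of $L^{2n/(n+2)}(B)$. Let $\eta\in C_c^\infty(B_3)$ be a radial cutoff equal to one in $B_2$. Let $\psi$ be the Green potential of $\nu$, and put $V=u_0+\eta U+\psi$.

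By (c), $\psi$ has only logarithmic singularities and $\|\psi\|_{L^{p+1}}\le C\e$. By (b),
\[
\int_B(Uu_0)^{\frac{p+1}2}\le C\e^{\frac{p+1}2}|\log\mu|=o(\e),\qquad\text{so}\quad\|(Uu_0)^{p/2}\|_*=o(\sqrt\e).
\]
Summing (a) over dyadic shells and using dominated convergence, we get
\[
\|R_gU\|_*=o(\sqrt\e),\qquad\int_B\big|R_g+\tfrac14|\pa h|^2\big|\,U^2=o(\e).
\]
The cutoff produces errors of size $O(\mu^\dd)=o(\sqrt\e)$. For $s,t>0$ we have
\begin{gather*}
|(s+t)^p-s^p-t^p|+s\big((s+t)^{p-1}-s^{p-1}\big)\le C(st)^{p/2},\\
s\,|(s+t)^p-s^p-t^p-ps^{p-1}t|\le C(st)^{(p+1)/2}.
\end{gather*}
Put $\mathcal E(u)=L_gu+u_+^p+\nu_0+\nu$. Since $\Delta_g$ acts as $\Delta$ on $\eta U$ and on $\eta Z_a$ for $a\in\mathcal I$, these estimates give
\begin{gather}
\|\mathcal E(V)\|_*+\|(L_g+pV^{p-1})(\eta Z_a)\|_*=o(\sqrt\e),\label{err}\\
\int\mathcal E(V)\eta Z_a=\frac{c_n}4\int_B|\pa h|^2UZ_a+p\int_BU^{p-1}Z_a(u_0+\psi)+o(\e).\label{proj}
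\end{gather}
The last integral, with its factor $p$, equals $1_{\{a=0\}}c_0\mu^\dd u_0(\xi)+\int Z_a\,d\nu+o(\e)$. For the part with $\psi$ we use the symmetry of the Green function and $-\Delta Z_a=pU^{p-1}Z_a$.

Let $\mathcal K$ be the orthogonal complement of the $\eta Z_a$, $a\in\mathcal I$, among the invariant functions in $H_0^1(B)$. The form of $-L_g-pV^{p-1}$ is uniformly invertible on $\mathcal K$. Otherwise there is a normalized sequence of almost null vectors. Its weak limit at scale one vanishes by (b). Its weak limit at scale $\mu$ vanishes by the nondegeneracy of the bubble, the orthogonality and the invariance. The potential term then tends to zero, which contradicts the coercivity of $-L_g$.

The contraction principle now gives $\varphi\in\mathcal K$ with $\|\varphi\|_{H^1}=o(\sqrt\e)$ such that $\mathcal E(V+\varphi)$ annihilates $\mathcal K$. It depends continuously on the data. Put $\Phi_a=\e^{-1}\langle\mathcal E(V+\varphi),\eta Z_a\rangle$. We have
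\[
|(V+\varphi)_+^p-V^p-pV^{p-1}\varphi|\,|\eta Z_a|\le CV^{p-1}\varphi^2 .
\]
Together with \eqref{err}, this shows that $\varphi$ changes \eqref{proj} only by $o(\e)$. The expansion of $\Phi_a$ follows. If all $\Phi_a$ vanish, then $\mathcal E(V+\varphi)=0$, and $u=V+\varphi$ is positive by the maximum principle.
\end{proof}

By standard regularity theory for the critical exponent, the solution $u$ lies in every $L^q(B)$, $q<\infty$, and is smooth off the support of $\nu_0+\nu$. For the same reason $u-u_0\to0$ locally uniformly away from $\lim\xi$ and $\operatorname{supp}\nu_0$. Likewise $\mu^\dd u(\xi+\mu y)\to U(y)$ locally uniformly away from the subspace in (c).

\begin{proof}[Proof of Theorem \ref{T2}]
Let $\Pi=\R e_n$. For a polynomial $f$ put $H=f(|y|^2)Y(y)$ and
\[
\mathcal B(t,\la)=\frac{c_n}8\int|\pa H|^2\,U_{te_n,\la}^2\,dy .
\]
By \eqref{qY}, $\mathcal B(0,\cdot)$ depends on $W$ only through a positive factor. Brendle and Marques \cite{BM} found, for each $25\le n\le51$, a cubic $f$ for which $\mathcal B(0,\cdot)$ has a strict local maximum. After rescaling $f$ we may therefore assume that $\pa_\la\mathcal B(0,1)<0$.

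The function $\mathcal B(\cdot,1)$ is an even polynomial of degree $12$. So there is $t_0>0$ such that $\pa_t\mathcal B(\pm t_0,1)$ have opposite signs and $\pa_\la\mathcal B(t,1)<0$ for $|t|\le t_0$.

Put $\xi_j=2^{-j}e_n$, $\rho_j=2^{-j-3}$, $a_j=2^{-j^2}$ and $\mu_j=2^{-j^3}$. With a radial cutoff $\zeta\in C_c^\infty(B_1)$ equal to one near $0$, define
\[
h(x)=\sum_{j\ge j_0}a_j\mu_j^8\,\zeta\Big(\frac{x-\xi_j}{\rho_j}\Big)H\Big(\frac{x-\xi_j}{\mu_j}\Big).
\]
Since $H$ has degree eight, the $j$th term is $O(a_j\rho_j^{-k})$ in $C^k$. So $h$ is smooth, and it is small in $C^2$ if $j_0$ is large.

We apply Lemma \ref{Lred} in $B=B_4$ with
\[
\mu=\mu_j,\qquad\e=a_j^2\mu_j^{16},\qquad\xi=\xi_j+t\mu_je_n,\qquad\nu_0=\hat\nu=0 .
\]
Condition (a) holds with $\gamma=9$. Let $v_0>0$ solve $L_gv_0=0$ in $B$ with $v_0=1$ on $\pa B$. For $A$ in a compact subset of $(0,\infty)$ put
\[
b=\frac{A\e\mu^{-\dd}}{c_0v_0(0)},
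\]
which tends to zero because $\dd<16$. Let $u_0$ be the small solution of $-L_gu_0=u_0^p$ with boundary value $b$. Then $u_0/b\to v_0$ in $C^2(\overline B)$, so (b) holds with $u_*=0$. Uniformly in $(A,t)$,
\[
\Phi_0=\dd^{-1}\pa_\la\mathcal B(t,1)+A+o(1),\qquad\Phi_n=\dd^{-1}\pa_t\mathcal B(t,1)+o(1).
\]
Choose $A_1>0$ small and $A_2$ large. By the Poincar\'e--Miranda theorem, $(\Phi_0,\Phi_n)$ has a zero in $[A_1,A_2]\times[-t_0,t_0]$ for every large $j$.

The resulting smooth solution $u_j$ satisfies $\sup_{B_1}u_j\ge c\mu_j^{-\dd}$. By the maximum principle, $u_j\ge bv_0\ge ca_j^2\mu_j^{16-\dd}$. Hence
\[
\Big(\sup_{B_1}u_j\Big)^\theta\inf_{B_2}u_j\ge ca_j^2\mu_j^{16-\dd-\dd\theta}\to\infty
\]
whenever $\theta>\frac{16}\dd-1=\frac{34-n}{n-2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
Let $\Pi$ be spanned by $e_1$ and $e_n$, and let $h=x_nY$ with $W$ small. The metric $g=e^h$ is real analytic. Since $|\pa h|^2=x_n^2|\pa Y|^2+|Y|^2$, there are $\alpha_1,\alpha_2>0$ with
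\begin{equation}\label{B3}
\frac{c_n}8\int_{\R^n}|\pa h|^2U_{\xi,\la}^2=\alpha_1\la^4\xi_n^2+\alpha_2\la^6\qquad(\xi\in\Pi).
\end{equation}
Start from a small positive invariant solution $u_1$ of $-L_gu_1=u_1^p$ in $B_4$, with $u_1\le1$. We add one bubble near each point $q_j=2^{-j}e_1$, $j\ge2$.

{\bf Step 1. Adding one bubble.} Suppose that $u_{j-1}>0$ solves $-L_gu=u^p+\nu_{j-1}$ in $B_{r_{j-1}}$ with $r_{j-1}>3$. Suppose also that $u_{j-1}$ lies in every $L^q$, that $\nu_{j-1}$ is supported in $B_1\cap\{x_1>\frac32\,2^{-j}\}$, and that $u_{j-1}\le2$ at all $q_i$ with $i\ge j$.

By unique continuation, the Dirichlet eigenvalues of $-L_g-pu_{j-1}^{p-1}$ in $B_r$ are strictly decreasing in $r$. So this operator is invertible for some radius $r_j\in(3,r_{j-1})$. We apply Lemma \ref{Lred} in $B_{r_j}$ with
\[
u_0=u_{j-1},\qquad\xi=q_j+\mu e_n,\qquad\e=\mu^6,\qquad\mu\to0 .
\]
Condition (a) holds with $\gamma=3$, and (b) holds because $\dd\ge6$. By \eqref{B3},
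\[
\Phi_a=F_a+\int Z_a\,d\hat\nu+o(1),\qquad F_1=0,\quad F_n=\frac{2\alpha_1}\dd,\quad F_0=\frac{4\alpha_1+6\alpha_2}\dd+A .
\]
Here $A=c_0u_{j-1}(q_j)\le2c_0$ if $n=14$, and $A=0$ otherwise. Fix $s\in(0,1)$, independent of $j$, so small that
\begin{equation}\label{ss}
1-2sF_0/F_n>s^2 .
\end{equation}
We take $\hat\nu$ on $P=\{y_{n-1}=0,\ y_n=-s\}$. In terms of $d\varpi=U\yy^{-2}d\hat\nu$, the equations $F_a+\int Z_a\,d\hat\nu=0$ read
\[
\int d\varpi=\frac{F_n}{2s},\qquad\int y_1\,d\varpi=0,\qquad\int|y|^2\,d\varpi=\frac{F_n}{2s}\Big(1-\frac{2sF_0}{F_n}\Big).
\]
The minimum of $|y|^2$ on $P$ is $s^2$. So by \eqref{ss} these equations have a solution with a smooth, nonnegative, invariant and compactly supported density.

The functions $1$, $y_1$, $|y|^2$ are linearly independent on any open subset of $P$. Hence this solution lies in a three-parameter affine family of such densities on which the three moments are coordinates. By Brouwer's theorem, for each small $\mu$ some member of the family makes all $\Phi_a$ vanish. For a small $\mu=\mu_j$, specified below, we obtain $u_j$ and $\nu_j=\nu_{j-1}+\nu$.

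{\bf Step 2. Passing to the limit.} Put $x_j^+=q_j+\mu_je_n$ and $x_j^-=q_j+(1-2s)\mu_je_n$. These points correspond to $y=0$ and $y=-2se_n$, which are not on $P$. So for small $\mu_j$ we have $u_j(x_j^-)\ge1$ and
\begin{equation}\label{gap}
u_j(x_j^+)\ge(1+3s^2)\,u_j(x_j^-).
\end{equation}
Let $K_j$ be the set of points of $\overline{B_3}$ at distance at least $\eta_j$ from $\operatorname{supp}\nu_{j-1}\cup\{q_j\}$. We choose $\eta_j\downarrow0$ so small that $K_j$ contains $x_i^\pm$ for $i<j$ and $q_i$ for $i>j$. We then take $\mu_j\le2^{-j^2}$ so small that
\begin{itemize}
\item $|u_j-u_{j-1}|\le2^{-j}$ on $K_j$;
\item $\nu_j-\nu_{j-1}$ is supported in the ball of radius $2^{-j-4}$ about $q_j$.
\end{itemize}
This preserves the hypotheses of Step 1.

Let $\zeta\in C_c^\infty((-\frac14,\frac14))$ be equal to one on $[-\frac18,\frac18]$, and define
\[
\Sg=\Big\{x\in B_3:\ x_{n-1}=0,\quad x_n=(1-s)\sum_{j\ge2}\mu_j\,\zeta(2^jx_1-1)\Big\}.
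\]
This is a smooth submanifold of dimension $n-2$. It contains $0$ and the supports of all $\nu_j$. Every compact subset of $B_3\setminus\Sg$ lies in $K_j$ for large $j$. Hence $u_j$ converges locally uniformly in $B_3\setminus\Sg$ to a nonnegative solution $u$. We have $|u-u_j|\le2^{-j}$ at $x_j^\pm$, so $u$ is not identically zero and is therefore positive.

The plane $\Pi$ is the fixed set of an isometry, and $g$ is Euclidean at its points. So the lines of $\Pi$ parallel to $e_n$ are geodesics. It follows that $x_j^+$ and $x_j^-$ both lie on $S_{s\mu_j}(z_j)$, where $z_j=q_j+(1-s)\mu_je_n\in\Sg$. By \eqref{gap},
\[
\liminf_{j\to\infty}\frac{u(x_j^+)}{u(x_j^-)}\ge1+3s^2>1 .
\]
Thus $u$ is not asymptotically symmetric.
\end{proof}

\begin{thebibliography}{99}

\bibitem{B} S. Brendle, Blow-up phenomena for the Yamabe equation, {\it J. Amer. Math. Soc.} {\bf 21} (2008), 951--979.

\bibitem{BM} S. Brendle, F. C. Marques, Blow-up phenomena for the Yamabe equation II, {\it J. Differential Geom.} {\bf 81} (2009), 225--250.

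\bibitem{CGS} L. Caffarelli, B. Gidas, J. Spruck, Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth, {\it Comm. Pure Appl. Math.} {\bf 42} (1989), 271--297.

\bibitem{CL} C.-C. Chen, C.-S. Lin, Local behavior of singular positive solutions of semilinear elliptic equations with Sobolev exponent, {\it Duke Math. J.} {\bf 78} (1995), 315--334.

\bibitem{CYY} Z. Chen, H. Yang, J. Yu, Qualitative analysis of positive singular solutions for a critical elliptic system in a punctured ball, arXiv:2606.26517.

\bibitem{H1} Z.-C. Han, Q. Jiang, H.-Y. Wang, J. Xiong, L. Zhang, Isolated singularities of solutions to the Yamabe equation in higher dimensions I, arXiv:2609.28323.

\bibitem{H2} Z.-C. Han, Q. Jiang, H.-Y. Wang, J. Xiong, L. Zhang, Isolated singularities of solutions to the Yamabe equation in higher dimensions II, arXiv:2610.24703.

\bibitem{HXZ} Z.-C. Han, J. Xiong, L. Zhang, Asymptotic behavior of solutions to the Yamabe equation with an asymptotically flat metric, {\it J. Funct. Anal.} {\bf 285} (2023), Paper No. 109982.

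\bibitem{JQSX} T. Jin, O. S. de Queiroz, Y. Sire, J. Xiong, On local behavior of singular positive solutions to nonlocal elliptic equations, {\it Calc. Var. PDE} {\bf 56} (2017), Paper No. 9.

\bibitem{KMS} M. Khuri, F. C. Marques, R. Schoen, A compactness theorem for the Yamabe problem, {\it J. Differential Geom.} {\bf 81} (2009), 143--196.

\bibitem{LP} J. Lee, T. Parker, The Yamabe problem, {\it Bull. Amer. Math. Soc.} {\bf 17} (1987), 37--91.

\bibitem{LZ} Y. Y. Li, L. Zhang, A Harnack type inequality for the Yamabe equation in low dimensions, {\it Calc. Var. PDE} {\bf 20} (2004), 133--151.

\bibitem{LiZhu} Y. Y. Li, M. Zhu, Uniqueness theorems through the method of moving spheres, {\it Duke Math. J.} {\bf 80} (1995), 383--417.

\bibitem{M} F. C. Marques, Isolated singularities of solutions to the Yamabe equation, {\it Calc. Var. PDE} {\bf 32} (2008), 349--371.

\bibitem{RO} M. Rubin, C. Ord\'o\~nez, Symmetric-tensor eigenspectrum of the Laplacian on $n$-spheres, {\it J. Math. Phys.} {\bf 26} (1985), 65--67.

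\bibitem{S} R. Schoen, Courses at Stanford University (1988) and New York University (1989), unpublished.

\bibitem{XZ} J. Xiong, L. Zhang, Isolated singularities of solutions to the Yamabe equation in dimension 6, arXiv:2006.13279.

\end{thebibliography}
\end{document}
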